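\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Hy{\mathbb{H}}

\begin{document}
\title[Willmore functional in hyperbolic manifolds]
{A sharp Willmore inequality for essential surfaces and minimizing tori in compact hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp inequality between the area and the Willmore functional of a closed surface which winds around a closed geodesic in a hyperbolic manifold, in any codimension. Together with the Willmore conjecture in the sphere, it solves the Willmore problem for tori in every closed orientable hyperbolic manifold $N$. If $L$ is the systole of $N$, then (a) the least energy of a torus of area $a$ is $a+\min\{2\pi^2,\pi^2L^2/a\}$ for every $a>0$, and the minimizers are Clifford tori or tubes about closed geodesics; (b) without constraint the infimum is $\min\{2\pi^2,2\pi L\}$, and it is attained if and only if $L\le\pi$; (c) in dimension three the bound in (b) holds for all non-spherical surfaces whose fundamental group has abelian image.
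\end{abstract}
\maketitle

\section{Introduction}

Let $f:\Sigma\to N$ be a smooth immersion of a closed connected surface in a Riemannian manifold of dimension $n\ge3$. We write $\mu(f)$ for its area and $H_f$ for the trace of its second fundamental form $A_f$. Its Willmore functional is
$$
W(f)=\frac14\int_\Sigma|H_f|^2\,d\mu_f .
$$

In $\R^n$ a minimizing torus exists by Simon \cite{S}, and its energy is $2\pi^2$. This was Willmore's conjecture. Marques and Neves \cite{M-N} proved it for $n=3$, where their bound holds in every positive genus. A recent preprint of Ni and Wang \cite{N-W} proves it for tori in all dimensions.

For a compact target much less is known. Minimizing spheres were constructed in \cite{K-M-S,La-M,M-R}, and critical tori of small area in \cite{I-M-M}. Chen and Li \cite{C-L} proved a bubble tree compactness theorem and deduced the existence of minimizers in three situations: spheres of small area; incompressible surfaces whose area is close to the least area in their homotopy class; and surfaces of given genus, for instance in negative curvature, when a strict inequality of Douglas type rules out degeneration. This leaves several questions. Can the restrictions on the area be dropped? When does the Douglas condition hold, and is it necessary? What are the infimum and the minimizers?

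We answer these questions for tori in hyperbolic manifolds. Such a torus is never incompressible: in a compact hyperbolic manifold, the image of its fundamental group is trivial or infinite cyclic. The first case is the classical Willmore problem. The second leads to the following setting.

\begin{defi}
Let $\gamma$ be a hyperbolic isometry of $\Hy^n$ with translation length $\ell>0$, and put $M_\gamma=\Hy^n/\langle\gamma\rangle$. A map into $M_\gamma$ is {\em essential} if it is nontrivial on fundamental groups. Suppose that $P\subset\Hy^n$ is a $\gamma$-invariant totally geodesic $3$-space containing the axis of $\gamma$. The image in $M_\gamma$ of the set of points of $P$ at distance $r>0$ from the axis is called a {\em tube of radius $r$}.
\end{defi}

A tube is a torus or a Klein bottle with principal curvatures $\coth r$ and $\tanh r$. Thus
\begin{equation}\label{tube}
\mu=\pi\ell\sinh 2r,\qquad W=\mu+\frac{\pi\ell}{\sinh 2r}=\mu+\frac{\pi^2\ell^2}{\mu}.
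\end{equation}
The first part of the paper shows that every tube is extremal, whatever its radius.

\begin{Thm}\label{main}
Every essential immersion $f:\Sigma\to M_\gamma$, $n\ge 3$, satisfies
\begin{equation}\label{main-ineq}
\mu(f)\,\big(W(f)-\mu(f)-\pi\chi(\Sigma)\big)\ \ge\ \pi^2\ell^2 ,
\end{equation}
with equality if and only if $f$ is a diffeomorphism onto a tube. In particular, an essential torus or Klein bottle has $W(f)\ge2\pi\ell$, and equality holds only for the tubes with $\sinh 2r=1$.
\end{Thm}

Nothing is assumed about embeddedness, symmetry, the conformal class or the position of $f$ relative to the axis.

The second part of the paper concerns a closed orientable hyperbolic manifold $N$ of dimension $n\geq3$. Let $L$ be the length of its shortest closed geodesic. A {\em tube in $N$} is the projection of a tube in a covering $M_\gamma$, $\gamma\in\pi_1(N)$. A {\em Clifford torus in $N$} is the projection of a torus in $\Hy^n\subset\mathbb S^n$ which is M\"obius congruent to the Clifford torus. Let $\beta_1(N,a)$ be the infimum of $W$ over immersed tori of area $a$. Let $\beta_1(N,a,\varphi)$ be the infimum over those which are also homotopic to a given map $\varphi:T^2\to N$.

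\begin{Thm}\label{area}
Let $a>0$ be arbitrary.

(1) Suppose that $\varphi_\#\pi_1(T^2)=\langle\gamma\rangle$, where $\gamma$ has translation length $\ell>0$. Then
$$
\beta_1(N,a,\varphi)=a+\frac{\pi^2\ell^2}{a}.
$$
The infimum is attained, and the minimizers are the tubes of area $a$ in this homotopy class.

(2) We have
$$
\beta_1(N,a)=a+\min\Big\{2\pi^2,\ \frac{\pi^2L^2}{a}\Big\},
$$
and the infimum is attained. The minimizers are the Clifford tori of area $a$ if $a<L^2/2$, the tubes of area $a$ about shortest closed geodesics if $a>L^2/2$, and both if $a=L^2/2$.
\end{Thm}

Removing the constraint gives the form which the Willmore conjecture takes in a compact hyperbolic manifold.

\begin{Thm}\label{free}
The infimum of $W$ over all immersed tori in $N$ is
$$
\min\{2\pi^2,\ 2\pi L\}.
$$
It is attained if and only if $L\le\pi$. The minimizers are then the tubes of radius $\frac12\log(1+\sqrt2)$ about shortest closed geodesics.
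\end{Thm}

The infimum of $W$ over spheres in $N$ is $4\pi$. So for smooth tori the Douglas type condition, that tori do strictly better than spheres, holds exactly when $L<2$. It is sufficient for existence but not necessary, since minimizers persist up to $L=\pi$. They can also fail to exist: by residual finiteness, every $N$ has a finite covering with $L>\pi$.

Inequality \eqref{main-ineq} weakens as the genus grows. In dimension three this loss can be avoided, as it is in the theorem of Marques and Neves.

\begin{Thm}\label{genus}
Let $n=3$ and let $\gamma$ preserve orientation. Every essential immersion $f:\Sigma\to M_\gamma$, of any genus, satisfies
$$
W(f)\ge2\pi\ell,\qquad\hbox{and}\qquad W(f)\ge\mu(f)+\frac{\pi^2\ell^2}{\mu(f)}\quad\hbox{if }\mu(f)\le\pi\ell .
$$
An embedding which gives equality in either bound is a tube. Consequently, if $\dim N=3$, $\Sigma$ is not a sphere, and $f:\Sigma\to N$ is an immersion with $f_\#\pi_1(\Sigma)$ abelian, then $W(f)\ge\min\{2\pi^2,2\pi L\}$.
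\end{Thm}

To prove Theorem \ref{main} we cut the surface by the hyperplanes orthogonal to the axis. The curvature of the slices is measured not in the hyperbolic metric but in a conformal product metric, in which these hyperplanes are hemispheres. On the hemisphere there is a weighted form of Fenchel's theorem. Its weight is exactly the conformal factor, and all circles about the pole are extremal. This is why \eqref{main-ineq} is sharp at every radius. Fenchel's theorem has long been used in the Willmore problem: for tubes in $\R^3$ by Shiohama and Takagi \cite{S-T}, and in Topping's integral geometric estimates by plane sections \cite{T}. Ni and Wang \cite{N-W} apply it to a curve of centres, whose speed they bound by the area and the energy of the Gauss map.

For Theorem \ref{genus} we use the weak inverse mean curvature flow of Huisken and Ilmanen \cite{H-I}; see \cite{L-N} for its use with Hawking masses in hyperbolic ends. The Hawking mass is too weak here. We keep the trace-free term in the growth formula and find that, in positive genus, the product $\mu\,(W-\mu)$ does not increase. The same formula forces the evolving surface to become a torus, and then Theorem \ref{main} applies.

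The results have definite limits. All of them require constant curvature, and we do not know whether \eqref{main-ineq} holds under the bound $K_N\le-1$. Theorem \ref{genus} is only three-dimensional, and it does not cover surfaces with nonabelian image. We prove nothing new about null-homotopic surfaces. For these we quote \cite{L-Y,M-N} when $n=3$, and the preprint \cite{N-W} when $n\ge4$. The preprint is needed only for Theorem \ref{area}\,(2) and Theorem \ref{free}.

\section{Slicing in a product metric - the basic estimate}

\subsection{A conformal change of metric}
Let $A^\circ$ be the trace-free part of $A$, and let $\overline K$ be the ambient sectional curvature of the tangent plane. The Gauss equation reads
\begin{equation}\label{gauss}
K=\overline K+\tfrac12\big(|H|^2-|A|^2\big)=\overline K+\tfrac14|H|^2-\tfrac12|A^\circ|^2 .
\end{equation}
By the Gauss--Bonnet formula,
\begin{equation}\label{E}
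E(f):=\int_\Sigma\Big(\frac14|H|^2+\overline K\Big)d\mu=2\pi\chi(\Sigma)+\frac12\int_\Sigma|A^\circ|^2d\mu .
\end{equation}
The last expression shows that $E$ is unchanged by a conformal change of the ambient metric. In a hyperbolic manifold,
$$
E(f)=W(f)-\mu(f).
$$

We take the upper half space model, in which we may assume that $\gamma(x',x_n)=e^\ell(Ox',x_n)$ with $O\in O(n-1)$. Write $x=e^s\omega$, where $\omega$ lies in the open hemisphere $S^{n-1}_+$ with pole $e_n$, and put $h=\omega\cdot e_n$. The hyperbolic metric is
$$
g=h^{-2}g_0,\qquad g_0=ds^2+g_{S^{n-1}},
$$
and $h=1/\cosh r$, where $r$ is the distance to the axis. The isometry $\gamma$ acts by $(s,\omega)\mapsto(s+\ell,O\omega)$. So $g_0$, $h$ and the $g_0$-parallel unit field $\partial_s$ descend to $M_\gamma$, and
$$
s:M_\gamma\to\R/\ell\Z
$$
is a homotopy equivalence. Its fibres are totally geodesic for $g_0$ and isometric to $S^{n-1}_+$. A tube is the quotient of $\R\times C$, where $C\subset S^{n-1}_+$ is an $O$-invariant circle centred at the pole, that is, a great circle of a parallel $\{h=\mathrm{const}\}$.

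Given an immersion $f:\Sigma\to M_\gamma$, we mark quantities computed in $g_0$ by the index $0$. We regard $s$ and $h$ as functions on $\Sigma$. The gradient $\nabla$ and the normal component $\partial_s^\perp$ refer to $g_0$, as do their norms. Note that
$$
|\nabla s|^2+|\partial_s^\perp|^2=1,\qquad \mu(f)=\int_\Sigma h^{-2}d\mu_0 .
$$

\begin{lem}\label{energy}
We have
\begin{align}
E(f)&=\int_\Sigma\Big(\frac14|H_0|^2+|\partial_s^\perp|^2\Big)d\mu_0\ \ge0,\label{pos}\\
\int_\Sigma|A_0|^2d\mu_0&=4E(f)-4\pi\chi(\Sigma)-2\int_\Sigma|\partial_s^\perp|^2d\mu_0 .\label{A0}
\end{align}
\end{lem}

\begin{proof}
In $\R\times S^{n-1}$ the sectional curvature of the tangent plane of $f$ is $1-|\nabla s|^2=|\partial_s^\perp|^2$. So \eqref{pos} is \eqref{E} computed in $g_0$. By \eqref{gauss},
$$
|A_0|^2=|H_0|^2-2K_0+2|\partial_s^\perp|^2 .
$$
Integrating and using \eqref{pos} gives \eqref{A0}.
\end{proof}

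\subsection{Total curvature of curves in a hemisphere}

\begin{lem}\label{fenchel}
Let $c$ be a smooth closed curve in $S^{n-1}_+$, parametrized by arc length $l$. Let $k$ be its geodesic curvature vector and $h=c\cdot e_n$. Then
\begin{equation}\label{F}
\int_c\frac{h\,|k|}{h^2+h'^2}\,dl\ \ge\ 2\pi .
\end{equation}
If $h$ is constant and equality holds, then $c$ is a circle centred at the pole, traversed once.
\end{lem}

\begin{proof}
The central projection $c/h$ is a closed curve in the hyperplane $\{x_n=1\}$. Its derivative is $v/h^2$, where
$$
v=hc'-h'c,\qquad |v|^2=h^2+h'^2>0 .
$$
Put $b=k\cdot e_n$. From $c''=k-c$ we get $h''=b-h$, and hence $v'=hk-bc$. The vectors $c,c',k$ are mutually orthogonal. Therefore $|v'|^2=h^2|k|^2+b^2$ and $v\cdot v'=h'b$, so that
$$
|v|^2|v'|^2-(v\cdot v')^2=h^2\big(|k|^2(h^2+h'^2)+b^2\big).
$$
Bessel's inequality for the unit vector $e_n$ gives
\begin{equation}\label{bessel}
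|k|^2(h^2+h'^2)+b^2\le|k|^2 .
\end{equation}
It follows that
$$
\Big|\Big(\frac{v}{|v|}\Big)'\Big|=\frac{\sqrt{|v|^2|v'|^2-(v\cdot v')^2}}{|v|^2}\le\frac{h|k|}{h^2+h'^2}.
$$
The integral of the left side is the total curvature of $c/h$, which is at least $2\pi$ by the theorem of Fenchel and Borsuk \cite{Fe,Bo}.

Suppose that $h\equiv\cos\alpha$ and equality holds in \eqref{F}. Then $b=h\neq0$ and \eqref{bessel} is an equality, so $e_n$ lies in the span of $c$ and $k$. Thus $k$ is normal to the parallel $\{h=\cos\alpha\}$, and $c$ is a geodesic of this sphere of radius $\sin\alpha$. Moreover $|k|=\cot\alpha$, so equality in \eqref{F} says that $c$ has length $2\pi\sin\alpha$.
\end{proof}

\subsection{The basic estimate}
Let $J=|ds\wedge dh|$, the norm being that of $(\Sigma,f^*g_0)$.

\begin{pro}\label{key}
If $f:\Sigma\to M_\gamma$ is an essential immersion, then
\begin{equation}\label{key-ineq}
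\pi^2\ell^2\le\Big(E(f)-\pi\chi(\Sigma)-\frac12\int_\Sigma|\partial_s^\perp|^2d\mu_0\Big)\int_\Sigma\frac{h^2}{(h^2+J^2)^2}\,d\mu_0 .
\end{equation}
\end{pro}

\begin{proof}
The map $s:\Sigma\to\R/\ell\Z$ is not null-homotopic, so it is onto. By Sard's theorem, for almost every $\sigma$ the level set $\Gamma_\sigma=\{s=\sigma\}$ is a nonempty finite union of circles on which $\nabla s\ne0$. The map $f$ immerses each of them in a fibre $S^{n-1}_+$.

Let $\tau$ be the unit tangent of $\Gamma_\sigma$ and $\eta=\nabla s/|\nabla s|$ its conormal. The fibre is totally geodesic, so the curvature vector $k$ of the curve in the fibre is also its curvature vector in $(M_\gamma,g_0)$. Hence
$$
k=A_0(\tau,\tau)+k_g\eta,\qquad \langle k,\partial_s\rangle=0,
$$
for a function $k_g$. The second relation gives $k_g|\nabla s|=-\langle A_0(\tau,\tau),\partial_s^\perp\rangle$. Therefore
\begin{equation}\label{meusnier}
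|k|^2|\nabla s|^2\le|A_0(\tau,\tau)|^2\big(|\nabla s|^2+|\partial_s^\perp|^2\big)\le|A_0|^2 .
\end{equation}
Along $\Gamma_\sigma$ we also have $J=|\nabla s|\,|h'|\le|h'|$. Lemma \ref{fenchel}, the coarea formula and \eqref{meusnier} now give
\begin{equation}\label{chain}
2\pi\ell\le\int_0^\ell\!\!\int_{\Gamma_\sigma}\frac{h|k|}{h^2+h'^2}\,dl\,d\sigma
\le\int_\Sigma\frac{h\,|A_0|}{h^2+J^2}\,d\mu_0 .
\end{equation}
Apply the Cauchy--Schwarz inequality and \eqref{A0}.
\end{proof}

\begin{rem}\label{weak}
Formulas \eqref{E}, \eqref{pos} and \eqref{key-ineq} remain valid for closed embedded $C^1$ surfaces with weak second fundamental form in $L^2$. Indeed, such a surface is a $C^1\cap W^{2,2}$ graph over a nearby smooth surface. Mollifying the graph gives smooth approximations in $C^1\cap W^{2,2}$, and every term in these formulas is continuous under this convergence.
\end{rem}

\section{Tubes and proof of Theorem \ref{main}}

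\begin{proof}[Proof of Theorem \ref{main}]
The first factor on the right of \eqref{key-ineq} is positive and at most $E(f)-\pi\chi(\Sigma)$. The second is at most $\int h^{-2}d\mu_0=\mu(f)$. This proves \eqref{main-ineq}, and tubes give equality by \eqref{tube}.

Conversely, assume that equality holds in \eqref{main-ineq}. Then
\begin{equation}\label{rigid}
\partial_s^\perp\equiv0,\qquad J\equiv0,
\end{equation}
and both inequalities in \eqref{chain} are equalities. By the first relation in \eqref{rigid}, $\partial_s$ is tangent to $f$. So $s:\Sigma\to\R/\ell\Z$ is a fibration and $\Sigma$ is swept out by any one level set under the flow of $\partial_s$. Since $\partial_sh=0$ and $J=0$, the function $h$ is constant on $\Sigma$.

Each component of $\Gamma_\sigma$ contributes at least $2\pi$ to the inner integral in \eqref{chain}. Hence, for almost every $\sigma$, the set $\Gamma_\sigma$ is connected and gives equality in \eqref{F}. By Lemma \ref{fenchel}, $f$ maps it diffeomorphically onto a circle $C$ centred at the pole. Flowing along $\partial_s$ for time $\ell$ returns $\Gamma_\sigma$ to itself, so $C$ is $O$-invariant. Thus $f$ is a diffeomorphism onto the tube determined by $C$.

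Finally, if $\chi(\Sigma)=0$, then
$$
W(f)\ge\mu(f)+\frac{\pi^2\ell^2}{\mu(f)}\ge2\pi\ell .
$$
The last inequality is an equality only for $\mu(f)=\pi\ell$, which for a tube means $\sinh2r=1$.
\end{proof}

\begin{rem}\label{weak-rigid}
Let $n=3$. By Remark \ref{weak}, \eqref{main-ineq} holds for connected essential embedded $C^1$ surfaces with $A\in L^2$, and equality still implies \eqref{rigid}. Then $h$ is constant, so the surface is the tube $\{r=\mathrm{const}\}$.
\end{rem}

\begin{rem}
Let $f:\Sigma\to\Hy^n$ be an immersion of a closed connected surface, and take as axis the geodesic through two points of $f(\Sigma)$ at maximal distance $d$. The range of $s$ contains an interval of length $d$, and the proof of Proposition \ref{key} gives
$$
\mu(f)\big(W(f)-\mu(f)-\pi\chi(\Sigma)\big)\ge\pi^2d^2 .
$$
This is a hyperbolic counterpart of the diameter estimate in \cite{S}.
\end{rem}

\section{Willmore functional for surfaces in compact hyperbolic manifolds}

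Let $N$ and $L$ be as in the introduction. An abelian subgroup of $\pi_1(N)$ is either trivial or generated by a hyperbolic isometry $\gamma$, whose translation length is at least $L$. An immersion with such a subgroup as image therefore lifts to $\Hy^n$, or to an essential immersion in $M_\gamma$. Lifting changes neither $\mu$ nor $W$.

For lifts to $\Hy^n$ we use the following known result. Here $\Hy^n$ is regarded conformally as a ball in $\mathbb S^n$.

\begin{thm}[\cite{L-Y,M-N,N-W}]\label{classical}
An immersed torus in $\mathbb S^n$ has $E\ge2\pi^2$, with equality if and only if it is M\"obius congruent to the Clifford torus. For $n=3$ the inequality holds for every closed connected immersed surface other than a sphere.
\end{thm}

\subsection{Prescribed area}

\begin{proof}[Proof of Theorem \ref{area}]
(1) A torus homotopic to $\varphi$ lifts to an essential torus in $M_\gamma$. Theorem \ref{main} gives the lower bound and the equality case, so it remains to find a tube in the class.

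Since $N$ is orientable, the rotational part $O$ of $\gamma$ lies in $SO(n-1)$. It therefore acts as a rotation on some $2$-plane. This plane gives tubes of every radius which are tori, and by \eqref{tube} one of them has area $a$. Any two epimorphisms $\Z^2\to\langle\gamma\rangle$ differ by an automorphism of $\Z^2$. As $N$ is aspherical, this tube has a parametrization homotopic to $\varphi$.

(2) By (1), the infimum over the tori of area $a$ which are not null-homotopic is $a+\pi^2L^2/a$. It is attained exactly by the tubes of area $a$ with $\ell=L$.

By Theorem \ref{classical}, a null-homotopic torus of area $a$ has $W=a+E\ge a+2\pi^2$, with equality exactly for Clifford tori. There are Clifford tori of every area. To see this, place a small one in the Poincar\'e ball and dilate it about the origin until it touches the boundary. Its hyperbolic area varies continuously. The area tends to $0$ when the torus shrinks, and to $\infty$ at first contact, by Fatou's lemma.

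Comparing $2\pi^2$ with $\pi^2L^2/a$ finishes the proof.
\end{proof}

\subsection{Minimizers without constraint}

\begin{proof}[Proof of Theorem \ref{free}]
We minimize $\beta_1(N,a)$ over $a>0$. The function $a+2\pi^2$ has infimum $2\pi^2$, which is not attained. The function $a+\pi^2L^2/a$ has minimum $2\pi L$, attained only at $a=\pi L$. So the infimum is $\min\{2\pi^2,2\pi L\}$, and it is attained if and only if $2\pi L\le2\pi^2$. In that case $\pi L>L^2/2$. By Theorem \ref{area} the minimizers are the tubes with $\ell=L$ and $\sinh2r=1$, that is, $r=\frac12\log(1+\sqrt2)$.
\end{proof}

\subsection{Surfaces of arbitrary genus in dimension three}
In this subsection $M=M_\gamma$ is an open hyperbolic solid torus. It has one end, and $H_2(M;\Z_2)=0$. A subset is called essential if its inclusion is. The mean curvature of a boundary is taken with respect to the outward normal, so that balls have $H>0$.

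The function $\log\sinh2r$ is a proper smooth solution of the level set equation
$$
\operatorname{div}\frac{\nabla u}{|\nabla u|}=|\nabla u|
$$
outside a tube; here $\nabla$ is the hyperbolic gradient. Hence the theory of Huisken and Ilmanen applies to $M$. We collect what we need from Sections 1, 3 and 5 of \cite{H-I}.

\begin{thm}[\cite{H-I}]\label{HI}
Let $\Omega\subset M$ be a nonempty precompact open set with smooth boundary. There is a proper locally Lipschitz function $u$ with $\{u<0\}=\Omega$ such that
\begin{equation}\label{weak-sol}
\int_G\big(|\nabla u|+u|\nabla u|\big)\le\int_G\big(|\nabla v|+v|\nabla u|\big)
\end{equation}
whenever $v$ is locally Lipschitz and $\{v\ne u\}$ lies in a compact set $G\subset M\setminus\overline\Omega$. Put $\Omega_0=\operatorname{int}\{u\le0\}$, $\Omega_t=\{u<t\}$ for $t>0$, and $\Sigma_t=\partial\Omega_t$. Then the following hold.

(a) $\Sigma_0$ is of class $C^{1,1}$ and $\mu(\Sigma_0)\le\mu(\partial\Omega)$. Almost everywhere, its mean curvature vanishes on $\Sigma_0\setminus\partial\Omega$ and equals $H_{\partial\Omega}\ge0$ on $\Sigma_0\cap\partial\Omega$.

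(b) Each $\Sigma_t$ is a closed $C^{1,\alpha}$ surface with bounded weak mean curvature, and $\mu(\Sigma_t)=e^t\mu(\Sigma_0)$. No precompact set containing $\Omega_t$ has smaller perimeter.

(c) For almost every $t$ the second fundamental form of $\Sigma_t$ is in $L^2$. For $0\le t_1<t_2$, with $R=-6$ the scalar curvature,
$$
\int_{\Sigma_{t_1}}\!H^2\ge\int_{\Sigma_{t_2}}\!H^2+\int_{t_1}^{t_2}\Big(-4\pi\chi(\Sigma_t)+\int_{\Sigma_t}\big(|A^\circ|^2+\tfrac12H^2+R\big)\Big)dt .
$$
\end{thm}

Statement (c) is the growth formula of \cite{H-I}, with the nonnegative term involving $\nabla H$ omitted.

\begin{lem}\label{topology}
If $\Omega$ is connected and essential, then for every $t>0$ the surface $\Sigma_t$ is connected and essential. In particular $\chi(\Sigma_t)\le0$.
\end{lem}

\begin{proof}
We first show that $\Omega_t$ is connected, following the proof of the connectedness lemma in \cite{H-I}. Otherwise $\Omega_t$ has a component $C$ whose closure misses $\overline\Omega$. Let $m=\min_{\overline C}u$, and choose $t'\in(m,t)$ with $t'<m+1$. In \eqref{weak-sol} take $v=\max\{u,t'\}$ on $C$ and $v=u$ elsewhere. This gives
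$$
\int_{C\cap\{u<t'\}}(1+u-t')|\nabla u|\le0 .
$$
So $u$ is locally constant on the nonempty precompact open set $C\cap\{u<t'\}$. This is impossible, because $u=t'$ on the boundary of that set.

By Theorem \ref{HI}\,(b), $M\setminus\overline{\Omega_t}$ has no bounded component, since filling one in would lower the perimeter. As $M$ has one end, $M\setminus\overline{\Omega_t}$ is connected. If $\Sigma_t$ had two components, some loop would cross one of them exactly once. This contradicts $H_2(M;\Z_2)=0$, so $\Sigma_t$ is connected.

The class $[ds]$ spans $H^1(M;\R)$. It is nonzero on $\overline{\Omega_t}\supset\Omega$. It is also nonzero on $M\setminus\Omega_t$, which contains all large tubes. If it vanished on $\Sigma_t$, the Mayer--Vietoris sequence would produce a class on $M$ equal to $[ds]$ on $\overline{\Omega_t}$ and to $0$ on $M\setminus\Omega_t$. No multiple of $[ds]$ has both properties. Hence $\Sigma_t$ is essential. Being orientable, it has $\chi(\Sigma_t)\le0$.
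\end{proof}

\begin{pro}\label{hull}
If $\Omega$ is connected and essential, then
$$
\mu(\Sigma_0)\,E(\Sigma_0)\ge\pi^2\ell^2 .
$$
Equality implies that $\Sigma_0$ is a tube.
\end{pro}

\begin{proof}
Write $\mu(t)$, $\chi(t)$ and $E(t)=W(\Sigma_t)-\mu(t)$ for the quantities of $\Sigma_t$.

{\bf Step 1.} Monotonicity.

By \eqref{E} and Remark \ref{weak}, for almost every $t$,
$$
\int_{\Sigma_t}|A^\circ|^2=2E(t)-4\pi\chi(t),\qquad\int_{\Sigma_t}H^2=4E(t)+4\mu(t).
$$
So the integrand in Theorem \ref{HI}\,(c) equals $4E-8\pi\chi-4\mu$. Since $\mu(t_2)-\mu(t_1)=\int_{t_1}^{t_2}\mu\,dt$, we obtain
$$
E(t_1)-E(t_2)\ge\int_{t_1}^{t_2}\big(E(t)-2\pi\chi(t)\big)\,dt .
$$
In other words, $E(t)+\int_0^t(E-2\pi\chi)$ is nonincreasing. Integrating $e^t$ against the differential of this function, and using Lemma \ref{topology}, we get
\begin{equation}\label{mono}
e^tE(t)+2\pi\int_0^te^\tau|\chi(\tau)|\,d\tau\le E(0).
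\end{equation}

{\bf Step 2.} The genus drops to one.

By \eqref{pos} and Remark \ref{weak}, $E(t)\ge0$ for almost every $t$. So \eqref{mono} gives
$$
\int_0^\infty e^\tau|\chi(\tau)|\,d\tau<\infty .
$$
As $\chi$ is integer valued, there are arbitrarily large $t$ for which $\Sigma_t$ is an essential torus with $A\in L^2$. For every such $t$, Remark \ref{weak-rigid} and \eqref{mono} yield
\begin{equation}\label{final}
\pi^2\ell^2\le\mu(t)E(t)=\mu(0)e^tE(t)\le\mu(0)\Big(E(0)-2\pi\int_0^te^\tau|\chi|\,d\tau\Big).
\end{equation}
This proves the inequality.

{\bf Step 3.} Equality.

If $\mu(0)E(0)=\pi^2\ell^2$, then \eqref{final} shows that $\chi=0$ almost everywhere. Hence \eqref{final} applies to almost every $t$ and is a chain of equalities. By Remark \ref{weak-rigid}, $\Omega_t=\{r<r_t\}$ for almost every $t$. Letting $t\downarrow0$, we find that $\{u\le0\}$ is a closed solid tube. Its radius is positive because it contains $\Omega$.
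\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
Let $F(a)=a+\pi^2\ell^2/a$ for $0<a\le\pi\ell$, and $F(a)=2\pi\ell$ for $a\ge\pi\ell$. This function is continuous and nonincreasing, and $F(a)\le a+\pi^2\ell^2/a$ for all $a>0$. The two bounds in the theorem say together that $W(f)\ge F(\mu(f))$.

Given $\epsilon>0$, take the domain $\Omega$ provided by Lemma \ref{enclose} in the appendix. By Theorem \ref{HI}\,(a),
$$
W(\Sigma_0)\le W(f)+\epsilon,\qquad\mu(\Sigma_0)\le\mu(f)+\epsilon .
$$
Proposition \ref{hull} then gives
\begin{equation}\label{end}
W(f)+\epsilon\ge\mu(\Sigma_0)+E(\Sigma_0)\ge\mu(\Sigma_0)+\frac{\pi^2\ell^2}{\mu(\Sigma_0)}\ge F(\mu(f)+\epsilon).
\end{equation}
Let $\epsilon\to0$.

If $f$ is an embedding, then $f(\Sigma)$ bounds a connected essential precompact domain. Taking this domain as $\Omega$, we have \eqref{end} with $\epsilon=0$. Equality in either bound of the theorem forces equality in Proposition \ref{hull}, so $\Sigma_0$ is a tube. Its mean curvature is positive everywhere, so $\Sigma_0\subset\partial\Omega$ by Theorem \ref{HI}\,(a). Since $\Sigma$ is connected, $f(\Sigma)=\Sigma_0$.

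For the last assertion we lift $f$. If the lift lies in $\Hy^3$, then $W(f)>E(f)\ge2\pi^2$ by Theorem \ref{classical}. Otherwise it is essential in some $M_\gamma$, and $W(f)\ge2\pi\ell\ge2\pi L$.
\end{proof}

\section{Appendix}

We show that an immersed surface can be enclosed in a smooth domain at arbitrarily small cost. Let $M$ be as in subsection 4.3, and write $H_+=\max\{H,0\}$.

\begin{lem}\label{enclose}
Let $f:\Sigma\to M$ be an essential immersion and let $\epsilon>0$. There is a connected essential precompact open set $\Omega$ with smooth boundary such that
$$
\mu(\partial\Omega)\le\mu(f)+\epsilon,\qquad\frac14\int_{\partial\Omega}H_+^2\le W(f)+\epsilon .
$$
\end{lem}

\begin{proof}
A $C^2$-small perturbation changes $\mu$ and $W$ arbitrarily little, so we may assume that $f$ is self-transverse. Near each of its points, $X=f(\Sigma)$ is then given in suitable coordinates by $y_1\cdots y_k=0$, where $k\le3$ is the number of sheets through the point. Let $U$ be the unbounded component of $M\setminus X$. Since $H_2(M;\Z_2)=0$, a generic loop meets $X$ an even number of times. So at a point with $k=1$, at most one side of $X$ belongs to $U$.

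Two such local defining functions $y_1\cdots y_k$ differ by a smooth nonvanishing factor. Using a partition of unity, we obtain a smooth function $\phi$ on $M\setminus X$ which vanishes outside a compact set, and which near $X$ is locally $\log|y_1\cdots y_k|$ plus a smooth function. After absorbing the smooth term into $y_1$, we may cover $X$ by finitely many charts in which
$$
\phi=\sum_{i=1}^k\log|y_i| .
$$
In these charts, slightly shrunk, we have
$$
|\nabla\phi|\ge c\sum_i\frac1{|y_i|},\qquad
\nabla^2\phi=\sum_i\Big(\frac{\nabla^2y_i}{y_i}-\frac{dy_i\otimes dy_i}{y_i^2}\Big)\le C|\nabla\phi|\,g .
$$

For small $\delta>0$ put
$$
\Omega^\delta=M\setminus\{x\in U:\phi(x)\ge\log\delta\}.
$$
This is a precompact open set containing $X$. Its boundary is smooth, with outward normal $\nabla\phi/|\nabla\phi|$. The mean curvature of $\partial\Omega^\delta$ is the tangential trace of $\nabla^2\phi/|\nabla\phi|$. It is therefore bounded above independently of $\delta$.

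In the charts, $\partial\Omega^\delta$ consists of components of $\{|y_1\cdots y_k|=\delta\}$. Hence its area within distance $\rho$ of the double curves of $X$ is $O(\rho)$, uniformly in $\delta$. Away from the double curves it converges smoothly, with multiplicity one, to $\partial U\subset X$ as $\delta\to0$. Letting first $\delta\to0$ and then $\rho\to0$, we conclude that
$$
\limsup_{\delta\to0}\mu(\partial\Omega^\delta)\le\mu(f),\qquad
\limsup_{\delta\to0}\frac14\int_{\partial\Omega^\delta}H_+^2\le W(f).
$$
Take for $\Omega$ the component of $\Omega^\delta$ which contains $X$, with $\delta$ small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} K. Borsuk: Sur la courbure totale des courbes ferm\'ees, {\em Ann. Soc. Polon. Math.} {\bf 20} (1947), 251--265.

\bibitem{C-L} J. Chen and Y. Li: Bubble tree of a class of conformal mappings and applications to Willmore functional, {\em arXiv:1112.1818}.

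\bibitem{Fe} W. Fenchel: \"Uber Kr\"ummung und Windung geschlossener Raumkurven, {\em Math. Ann.} {\bf 101} (1929), 238--252.

\bibitem{H-I} G. Huisken and T. Ilmanen: The inverse mean curvature flow and the Riemannian Penrose inequality, {\em J. Differential Geom.} {\bf 59} (2001), 353--437.

\bibitem{I-M-M} N. Ikoma, A. Malchiodi and A. Mondino: Embedded area-constrained Willmore tori of small area in Riemannian three-manifolds I: minimization, {\em Proc. London Math. Soc.} {\bf 115} (2017), 502--544.

\bibitem{K-M-S} E. Kuwert, A. Mondino and J. Schygulla: Existence of immersed spheres minimizing curvature functionals in compact 3-manifolds, {\em Math. Ann.} {\bf 359} (2014), 379--425.

\bibitem{La-M} T. Lamm and J. Metzger: Minimizers of the Willmore functional with a small area constraint, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 30} (2013), 497--518.

\bibitem{L-N} D. Lee and A. Neves: The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass, {\em Comm. Math. Phys.} {\bf 339} (2015), 327--352.

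\bibitem{L-Y} P. Li and S.-T. Yau: A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, {\em Invent. Math.} {\bf 69} (1982), 269--291.

\bibitem{M-N} F. C. Marques and A. Neves: Min-max theory and the Willmore conjecture, {\em Ann. of Math. (2)} {\bf 179} (2014), 683--782.

\bibitem{M-R} A. Mondino and T. Rivi\`ere: Willmore spheres in compact Riemannian manifolds, {\em Adv. Math.} {\bf 232} (2013), 608--676.

\bibitem{N-W} R. Ni and P. Wang: The Willmore conjecture for 2-tori in the $n$-sphere, {\em arXiv:2612.14351}.

\bibitem{S-T} K. Shiohama and R. Takagi: A characterization of a standard torus in $E^3$, {\em J. Differential Geom.} {\bf 4} (1970), 477--485.

\bibitem{S} L. Simon: Existence of surfaces minimizing the Willmore functional, {\em Comm. Anal. Geom.} {\bf 1} (1993), 281--326.

\bibitem{T} P. Topping: Towards the Willmore conjecture, {\em Calc. Var. Partial Differential Equations} {\bf 11} (2000), 361--393.

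\end{thebibliography}
\end{document}
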